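\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sym}[1]{\langle #1\rangle}

\title{Parallelisms in projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime power $q$ and an integer $k\ge2$, and let $n$ be a sufficiently large multiple of $k$. We prove that the $k$-dimensional subspaces of $\F_q^n$ can be partitioned into spreads. This is the $q$-analogue of Baranyai's theorem, and it settles the existence problem for parallelisms in large dimension. We also determine the chromatic index of every projective space of large dimension over $\F_q$.
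\end{abstract}

\section{Introduction}

A hypergraph may have many perfect matchings and still be hard to partition into them. Baranyai \cite{Bar} found such a partition for the $k$-subsets of an $n$-set whenever $k$ divides $n$. The same question for the subspaces of a finite vector space has been studied since the 1970s. In this paper we answer it when the dimension is large.

Let $V=\F_q^n$ and $k\ge 2$. A \emph{point} is a $1$-dimensional subspace. We write $P$ for the set of points of $V$, put $N=|P|$, and identify a subspace with its set of points. A \emph{block} is a $k$-dimensional subspace. Every block has $t=(q^k-1)/(q-1)$ points, and every point lies in the same number $D$ of blocks. The \emph{degree} $d_H(x)$ of a point $x$ in a family $H$ of blocks is the number of members of $H$ containing $x$.

A \emph{tiling} of a set of points is a partition of it into blocks. A tiling of $P$ is a \emph{spread}, and it is classical that spreads exist if and only if $k\mid n$. A \emph{parallelism} is a partition of the set of all blocks into spreads, necessarily $D$ of them.

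The infinite families of parallelisms known to us all have $k=2$, in which case blocks are called \emph{lines}.

\begin{theorem}[\cite{Bak,Beu74,Den,XF}]
Let $k=2$ and let $n$ be even. A parallelism exists if $n$ is a power of $2$, or if $q\in\{2,3,4,8,16\}$.
\end{theorem}

For $3\le k<n$ the only case we know to have been solved is $(q,k,n)=(2,3,6)$, see \cite{Sar}. For general parameters Etzion \cite{Etz} asked how many pairwise disjoint spreads can be found, and Zhang and Zhou \cite{ZZ} obtained a proportion $t/N$ of the $D$ that a parallelism requires. We show that all $D$ can be found.

\begin{theorem}\label{par}
For every prime power $q$ and every $k\ge2$ there is an $n_0$ such that the $k$-dimensional subspaces of $\F_q^n$ admit a parallelism whenever $n\ge n_0$ and $k\mid n$.
\end{theorem}

Two related results are the existence of subspace designs, due to Keevash, Sah and Sawhney \cite{KSS}, and the minimum degree version of Baranyai's theorem, due to Cheng, Glock and Lane \cite{CGL}. The latter concerns dense hypergraphs. The hypergraph of blocks is sparse, and it has obstructions of its own.

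\begin{example}\label{ex}
Let $q=2$, so that the points are the nonzero vectors. The points of a block sum to zero, and hence so do the points of any set that has a tiling. Thus replacing one point of such a set by another always destroys all its tilings.
\end{example}

We prove Theorem~\ref{par} in a stronger form, which allows a few blocks to be deleted and a few holes to be prescribed in each spread. Condition (ii) excludes obstructions like that of Example~\ref{ex}.

\begin{theorem}\label{main}
Fix $q$, $k\ge2$ and $\beta>0$, and let $n$ be sufficiently large. Let $H$ be a family of blocks and let $Z_c$, $c\in C$, be sets of points. Suppose that
\begin{enumerate}[\upshape(i)]
\item $|Z_c|\le N^{1-\beta}$ for all $c$, and each point lies in at most $N^{-\beta}D$ of the sets $Z_c$ and in at most $N^{-\beta}D$ blocks outside $H$;
\item the characteristic vector of each $P\setminus Z_c$ is an integer combination of characteristic vectors of blocks;
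\item $d_H(x)=|\{c: x\notin Z_c\}|$ for every point $x$.
\end{enumerate}
Then $H$ has a partition $(H_c)_{c\in C}$ in which $H_c$ is a tiling of $P\setminus Z_c$.
\end{theorem}

Theorem~\ref{par} is the case in which $H$ consists of all blocks, $|C|=D$ and every $Z_c$ is empty. In the same way, any $N^{-\beta}D$ or fewer pairwise disjoint spreads extend to a parallelism. Section~\ref{problems} contains an application with $k\nmid n$ and some questions.

One step of our proof resembles the method by which Aharoni, Georgakopoulos and Spr\"ussel \cite{AGS} found perfect matchings in $r$-partite $r$-graphs. They contract tuples to single vertices, solve a matching problem of lower uniformity by local exchanges, and then undo the contraction. By Example~\ref{ex} a single point cannot be passed from one tiling to another, but the point set of a whole block can. In Lemma~\ref{machine} we contract such sets, which leaves bipartite matching problems. To undo the contraction we use a linear analogue of another tool from \cite{AGS}, the partition of a complete partite hypergraph into perfect matchings.

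Several other ideas are borrowed. The proof follows the absorbing method \cite{RRS}, with absorbers that serve all possible leftovers at once, as in Delcourt and Postle \cite{DP}. Absorbers for zero-sum sets appear in M\"uyesser and Pokrovskiy \cite{MP}, and flexible bipartite graphs were introduced for absorption by Montgomery \cite{Mon}. The splitting and elimination in Lemma~\ref{clean} come from Keevash \cite{Kee}; see \cite{KSS} for subspaces. The local correction of weights in Lemma~\ref{approx} is modelled on \cite{GKLO}.

\section{Proof of Theorem~\ref{main}}

Apart from the inequalities of Chernoff and McDiarmid, we need one external result.

\begin{theorem}[Ehard, Glock and Joos {\cite[Theorem 1.2]{EGJ}}]\label{egj}
Let $\delta\in(0,1)$, $r\ge2$ and $\zeta=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Consider an $r$-uniform hypergraph with edge set $E$ in which every vertex lies in at most $\Delta$ edges, every two vertices lie in at most $\Delta^{1-\delta}$ edges, and $|E|\le\exp(\Delta^{\zeta^2})$. Given at most $\exp(\Delta^{\zeta^2})$ functions $\omega:E\to\mathbb R_{\ge0}$, each with $\omega(E)\ge\Delta^{1+\delta}\max\omega$, there is a matching $\mathcal M$ such that $\omega(\mathcal M)=(1\pm\Delta^{-\zeta})\omega(E)/\Delta$ for all of them.
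\end{theorem}

Fix $H$ and the sets $Z_c$ as in Theorem~\ref{main}, and call the elements of $C$ \emph{colours}. Implied constants depend only on $q,k,\beta$. We have $D=\Theta(N^{k-1})$ and $|C|=(1+o(1))D$, and two points lie in $O(D/N)$ common blocks. We use three terms for size.
\begin{itemize}
\item A set or an integer vector is \emph{short} if its size or $\ell_1$-norm is $n^{O(1)}$. Note that $n^{O(1)}=N^{o(1)}$.
\item A set of points is \emph{small} if its size is at most $N^{1-\Omega(1)}$.
\item A list of point sets, possibly with repetitions, is \emph{sparse} if each point lies in at most $N^{-\Omega(1)}D$ of them.
\end{itemize}
The exponents will deteriorate as we proceed, but only a bounded number of times.

We shall often perform a sequence of steps, each of which selects a short set of new points and can avoid any given small set. Each step has a weight, which is $1$ unless stated otherwise. For some constant $\gamma>0$ the weights will be at most $N^{-\gamma}D$, with sum at most $N^{1-\gamma}D$. The \emph{load} of a point is the total weight of the steps that have selected it. At most $n^{O(1)}N^{1-\gamma/2}$ points ever have load above $N^{-\gamma/2}D$. Each step can therefore avoid these points as well, and then no load exceeds $2N^{-\gamma/2}D$. We call this choosing the new points \emph{evenly}.

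Sets are identified with their characteristic vectors. For a formal integer combination $f$ of blocks, let $\partial f\in\Z^P$ be the corresponding combination of point sets. Let $\Lambda$ be the image of $\partial$, let $A=\Z^P/\Lambda$, and write $[z]$ for the \emph{class} of $z$ in $A$. Put $M=tq^{k-1}$.

\begin{lemma}\label{lattice}
\begin{enumerate}[\upshape(a)]
\item If $x$ is a point of a $(k+1)$-dimensional subspace $W$, then $Mx$ is an integer combination of the blocks in $W$ with coefficients $O(1)$. In particular $MA=0$.
\item There is a short set $S$ of points whose classes generate $A$.
\item Every short $z\in\Lambda$ equals $\partial f$ for some short $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Within $W$, a point lies in $t$ blocks and two points lie in $t'=t-q^{k-1}$ blocks. Hence $t\sum_{x\in B\subset W}B-t'\sum_{B\subset W}B=Mx$, which proves (a).

Call a vector \emph{cheap} if it is $\partial f$ for a short $f$. Write $V=V_0\oplus V_1$ with $\dim V_0=k$, fix coordinates in $V_1$, and let $b_1,\dots,b_t$ be vectors spanning the points of $V_0$. Each point outside $V_1$ is spanned by a unique vector $b_i+v$ with $v\in V_1$. Let $S$ consist of those for which $v$ has at most $t-2$ nonzero coordinates. Then $S$ is short. We claim that for every point $x$ there is a $\sigma(x)\in\Z^S$ such that $x-\sigma(x)$ is cheap. This implies (b).

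A point $x$ of $V_1$ spans, with a hyperplane of $V_0$, a block whose other points lie outside $V_1$. So it suffices to consider the points spanned by the vectors $b_i+v$, for a fixed $i$. Denote such a point by $\xi^v$, and multiply by the rule $\xi^v\xi^{v'}=\xi^{v+v'}$. The graph $B_g$ of a linear map $g:V_0\to V_1$ is a block. Given $v\in V_1$ and $v_j\in V_1$ for $j\ne i$, choose linear maps with $g(b_i)=v$, $h_j(b_i)=v_j$ and $h_j(b_j)=0$. Then
\begin{equation}\label{cube}
\partial\sum_{J\subseteq\{1,\dots,t\}\setminus\{i\}}(-1)^{t-1-|J|}B_{g+\sum_{j\in J}h_j}
=\xi^v\prod_{j\ne i}(\xi^{v_j}-1),
\end{equation}
because for $j\neq i$ the points lying over $b_j$ cancel in pairs.

Now write any $v\in V_1$ as a sum of $\ell\le n$ vectors $e_1,\dots,e_\ell$ with one nonzero coordinate each. Put $y_j=\xi^{e_j}-1$ and $y_J=\prod_{j\in J}y_j$. Then
\[
\xi^v=\prod_{j\le\ell}(1+y_j)=\sum_{|J|\le t-2}y_J+\sum_{|J|=t-1}y_J\prod_{j>\max J}(1+y_j).
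\]
The first sum is supported on $S$. The second has at most $n^{t-1}$ terms, all of the form \eqref{cube}. The claim follows.

Extend $\sigma$ linearly. For every block $B$ the vector $\sigma(B)=B-(B-\sigma(B))$ is cheap. The subgroup of $(\Z/M\Z)^S$ generated by these vectors is generated by at most $|S|\log_2M$ of them, say by the $\sigma(B_j)$. Thus for a short $z\in\Lambda$ we have $\sigma(z)=\sum_j\lambda_j\sigma(B_j)+Mw$, where $0\le\lambda_j<M$ and $w$ is a short integer vector. By (a), $Mw$ is cheap. So is $z-\sigma(z)$, and (c) follows.
\end{proof}

Fix a decomposition $A=\bigoplus_{i\in I}\Z a_i$ into nontrivial cyclic groups, with $|I|\le|S|$. The order $m_i$ of $a_i$ divides $M$.

The next two lemmas provide our basic configuration and a way of placing it.

\begin{lemma}\label{three}
Let $B$ be a block in a $2k$-dimensional space $W$. There are a tiling $\cS$ of $W$ and two tilings of $W\setminus B$ such that no two of the three share a block, and each member of $\cS$ meets $B$ in at most one point.
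\end{lemma}

\begin{proof}
Let $F=\F_{q^k}$. We may take $W=F^2$ and $B=\{(x,x^q):x\in F\}$. Let $\cS$ consist of the $1$-dimensional $F$-subspaces. Nonzero vectors $(x,x^q)$ and $(y,y^q)$ lie in the same member only if $x/y\in\F_q$. Hence $t$ members meet $B$, each in one point, and $q^k+1-t\le q^k-2$ members miss it.

Now change coordinates over $\F_q$ so that $B=0\times F$. The blocks missing $B$ are the graphs of the $\F_q$-linear maps $F\to F$. Every coset of the additive group of maps $x\mapsto ax$, $a\in F$, gives a tiling of $W\setminus B$. There are $q^{k^2-k}\ge q^k$ cosets, so two of these tilings contain no member of $\cS$.
\end{proof}

\begin{lemma}\label{embed}
Let $\Gamma$ be a short set of points in a finite vector space $V^*\supseteq V$. Let $Q\subseteq P$ be small and let $\cE$ be a sparse family of blocks of $V$. Some linear map $V^*\to V$, equal to the identity on $V$, has the following properties. It takes the points of $\Gamma$ to distinct points, and those of $\Gamma\setminus P$ to points outside $Q$. It takes no block $B\subseteq\Gamma$ with $|B\cap P|\le1$ to a member of $\cE$.
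\end{lemma}

\begin{proof}
Choose the map uniformly at random. A vector outside $V$ has a uniformly distributed image. So a given point collapses to zero, or two given points get the same image, with probability $O(1/N)$. A point outside $P$ lands in $Q$ with probability at most $|Q|/N$. If the image of $B$ is a block, then it is uniform among all blocks, or among all blocks through the point $B\cap P$. So it lies in $\cE$ with probability $N^{-\Omega(1)}$. There are only $n^{O(1)}$ events to avoid.
\end{proof}

A \emph{trade} is a pair $(F^+,F^-)$ of tilings of the same set, its \emph{support}. In sums it stands for the formal combination $F^+-F^-$. We can use trades to remove multiplicities.

\begin{lemma}\label{clean}
Let $f$ be a short combination of blocks, and call the points of these blocks old. Let $Q$ be small and $\cE$ sparse. There are short sets $F^+,F^-$ of blocks outside $\cE$ such that
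\begin{enumerate}[\upshape(a)]
\item $f-(F^+-F^-)$ is a sum of $n^{O(1)}$ trades with supports of size $O(1)$, and so $\partial F^+-\partial F^-=\partial f$;
\item no old point is covered by both $F^+$ and $F^-$, and no other point is covered twice by either of them;
\item all points of these blocks and trades that are not old lie outside $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in an extension of $V$, adding direct summands as required. Regard $f$ as a list of signed blocks. To \emph{split} a term $\pm B$, add a new $k$-dimensional summand $E$ and apply Lemma~\ref{three} to $W=B\oplus E$. Replace the term by $\pm(\cS-\cS')$, where $\cS'$ tiles $W\setminus B$. This adds a trade. The numbers of positive and of negative blocks at each existing point do not change, and each point created lies in one block of each sign.

Split every term of $f$. Every block now has at most one point in $V$, and such a point is old. Then split once more every block $B$ containing an old point $x$. Exactly one of the blocks replacing $B$ contains $x$, and it meets $B$ only in $x$. Thus each block through an old point now has its own summand from the second round, and all its other points have nonzero component in that summand.

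At each old point $x$ form as many disjoint pairs $(B^+,B^-)$ of a positive and a negative block as possible. Consider one pair, with summands $E^+,E^-$. Since $B^+\cap B^-=\{x\}$, adding a new $1$-dimensional summand $E'$ to the span of $B^+$ and $B^-$ gives a $2k$-dimensional space $W$. Replace $B^+$ by a positive tiling of $W\setminus B^-$, and $B^-$ by a negative tiling of $W\setminus B^+$. This again adds a trade. It removes one block of each sign at $x$, and preserves both counts at the other points of $B^+\cup B^-$.

Every remaining point of $W$ gets one block of each sign. Such a point has a nonzero component in $E'$, or in both $E^+$ and $E^-$. It therefore did not occur before, and does not occur for any other pair. After all pairs are treated, (a) and (b) hold in the extension, and each block still has at most one point in $V$. Apply Lemma~\ref{embed} to the set of all points used.
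\end{proof}

We note three consequences of (a) and (b). An old point at which $\partial f$ vanishes is covered by neither family. If $\partial f=0$ then $(F^+,F^-)$ is a trade. If $\partial f$ is a set $T$, then $F^-$ tiles a set $O$ of new points and $F^+$ tiles $T\cup O$.

Our first absorber will complete each colour separately.

\begin{lemma}\label{points}
Let $(Y_c)_{c\in C}$ be a sparse list of small sets and let $\cE$ be sparse. There are a sparse list of small sets $R_c\subseteq P\setminus(Y_c\cup Z_c)$ with $[Y_c\cup R_c]=0$, and pairwise disjoint families $\cF_c$ of blocks outside $\cE$ whose union is sparse, with the following property. If $Y'\subseteq Y_c$ and $[Y'\cup R_c]=0$, then $\cF_c$ contains a tiling of $Y'\cup R_c$.
\end{lemma}

\begin{proof}
We treat the colours in turn. All new points for $c$ are chosen evenly, outside $Y_c\cup Z_c$ and outside the points already chosen for $c$. There will be at most $n^{O(1)}|Y_c|$ steps for this colour.

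An \emph{$i$-packet} is a short set of class $a_i$. We can always find one consisting of new points. Indeed, $a_i$ is a sum of at most $M|S|$ terms $-[s]$ with $s\in S$, and $-[s]=[B\setminus\{s\}]$ for any block $B$ through $s$. By Lemma~\ref{embed} these punctured blocks can be chosen disjoint and outside any small set.

For each $y\in Y_c$ choose a \emph{bundle} of packets with total class $-[y]$, using fewer than $m_i$ $i$-packets for each $i$. For each $i$ arrange the $i$-packets of all the bundles in a row, and insert $m_i$ spare $i$-packets after each of them. The following sets have class zero, and we call them \emph{zero sets}: each point $y$ together with its bundle, and each union of $m_i$ packets lying within at most $2m_i$ consecutive places of row $i$. Every point lies in $O(1)$ zero sets.

For each zero set $T$, Lemmas~\ref{lattice}(c) and~\ref{clean} give a set $O_T$ of new points and tilings of both $O_T$ and $T\cup O_T$. We choose their blocks outside $\cE$ and different from all blocks chosen earlier. Let $R_c$ be the union of the packets and the sets $O_T$, and let $\cF_c$ be the union of these tilings. Each point of $Y_c\cup R_c$ lies in $O(1)$ blocks of $\cF_c$. So the family of chosen blocks stays sparse throughout, as Lemma~\ref{clean} requires.

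The spare packets have total class zero, so $[Y_c\cup R_c]=0$. Suppose that $[Y'\cup R_c]=0$, that is, $[Y_c\setminus Y']=0$. Remove each $y\in Y'$ together with its bundle. The remaining packets have total class zero, so their number in row $i$ is divisible by $m_i$. No two removed packets are adjacent. Cutting what is left of the row into consecutive groups of $m_i$ packets therefore gives zero sets. We have now partitioned $Y'$ and the packets into zero sets. Use the tiling of $T\cup O_T$ for these sets $T$, and the tiling of $O_T$ for all others.
\end{proof}

These absorbers leave some of their blocks unused, and we do not know in advance which. We shall, however, know the degrees of the unused family. The next two lemmas show that this is enough.

\begin{lemma}\label{trades}
For every sparse family $X$ of blocks there is a list of trades, whose supports are short and form a sparse list, with the following property. If $L,L_0\subseteq X$ and $\partial L=\partial L_0$, then $L-L_0$ is the sum of a sublist.
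\end{lemma}

\begin{proof}
Let the degrees in $X$ be at most $N^{-\gamma}D$, where $0<\gamma<1$. Put $J=\lceil N^{1-\gamma/2}\rceil$. Give each point $x$ an \emph{index} $j(x)\in\{1,\dots,J\}$, using each index $O(N^{\gamma/2})$ times.

Take a Singer cycle, that is, a linear map permuting $P$ cyclically, and let $S_j$ be the image of $S$ under its $j$th power. Each point lies in at most $|S|$ of the sets $S_1,\dots,S_J$. Since $\Lambda$ is invariant under invertible linear maps, each $S_j$ generates $A$. Choose a short vector $z_{ij}$ of class $a_i$ supported on $S_j$. Finally, write $[x]=\sum_i\kappa_i(x)a_i$ with $0\le\kappa_i(x)<m_i$.

We introduce four kinds of \emph{symbols}. Each has a \emph{value} in the free abelian group generated by $P$ and by new letters $u_{ij}$:
\begin{align*}
\sym{B}&\mapsto \sum_{x\in B}x\quad(B\in X),&
\sym{x}&\mapsto x-\sum_i\kappa_i(x)u_{i,j(x)}\quad(x\in P),\\
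\sym{i,j}&\mapsto m_iu_{ij},&
\sym{i,j,j'}&\mapsto u_{ij}-u_{ij'}\quad(j<j').
\end{align*}
The indices of a symbol are those of its points for the first two kinds, and its entries $j,j'$ for the last two. The following substitutions preserve values:
\begin{align}
\sym B&\to\sum_{x\in B}\sym x+\sum_i\Bigg(\sum_{\substack{x\in B\\ j(x)<j^*}}\kappa_i(x)\sym{i,j(x),j^*}+\frac{\sum_{x\in B}\kappa_i(x)}{m_i}\sym{i,j^*}\Bigg),\label{r1}\\
m_i\sym{i,j,j'}&\to\sym{i,j}-\sym{i,j'},\label{r2}\\
\sym{i,j,j'}&\to\sym{i,j,j'-1}+\sym{i,j'-1,j'}\qquad(j'>j+1).\label{r3}
\end{align}
In \eqref{r1}, $j^*$ is the largest index of $\sym B$, and the fraction is an integer because $[B]=0$. The difference of the two sides of a substitution, with either sign, is a \emph{relation}.

View $L-L_0$ as a combination of the symbols $\sym B$. Its value is zero. First remove all these symbols by \eqref{r1}. The coefficient of $\sym{i,j,j'}$ is then $O(\mu_{jj'})$, where $\mu_{jj'}$ counts the blocks of $X$ having both indices $j$ and $j'$. Next go through the symbols $\sym{i,j,j'}$ in decreasing order of $j'-j$. Bring the coefficient into $\{0,\dots,m_i-1\}$ by \eqref{r2}, and if $j'>j+1$ remove the rest by \eqref{r3}. Each instance of \eqref{r3} is used fewer than $M$ times. Hence each instance of \eqref{r2} is used $O(\mu_{jj'}+1)$ times if $j'>j+1$, and $O(\mu_{jj'}+J)$ times if $j'=j+1$.

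What remains has value zero and involves only the symbols $\sym x$, $\sym{i,j}$ and $\sym{i,j,j+1}$, the last with coefficients in $\{0,\dots,m_i-1\}$. The coordinate $x$ shows that $\sym x$ does not occur. The coordinates $u_{i1},u_{i2},\dots$, taken in turn modulo $m_i$, show that no $\sym{i,j,j+1}$ occurs. Then no $\sym{i,j}$ occurs either. So $L-L_0$ is the sum of the relations used.

Let $\cR$ list every relation as many times as the above bounds allow it to be used. This list does not depend on $L$ or $L_0$, and its members are short. A given index belongs to $O(N^{-\gamma/2}D)$ of the symbols $\sym B$, and $J=O(N^{-\gamma/2}D)$ because $k\ge2$. Consequently
\begin{equation}\label{load}
\text{each index occurs in at most $n^{O(1)}N^{-\gamma/2}D$ members of $\cR$.}
\end{equation}

It remains to translate symbols into blocks. Substituting $z_{ij}$ for $u_{ij}$ turns the value of a symbol $s$ into a short vector $z_s\in\Lambda$. Put $f_{\sym B}=B$. For every other symbol, Lemmas~\ref{lattice}(c) and~\ref{clean} give a short $f_s$ with $\partial f_s=z_s$, whose blocks use only the support of $z_s$ and new points. Choose the new points evenly, the weight of $s$ being the number of members of $\cR$ that involve it. This is permitted by \eqref{load}.

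Replacing every $s$ by $f_s$ turns each member of $\cR$ into a short combination $f$ of blocks with $\partial f=0$. The point sets of these combinations form a sparse list. For the new points this holds by their choice. If $y$ is in the support of $z_s$, then $s$ has the index $j(y)$ or one of the at most $|S|$ indices $j$ with $y\in S_j$, and \eqref{load} applies. Finally, Lemma~\ref{clean} expresses each such $f$ as a sum of $n^{O(1)}$ trades with short supports. Choose the new points evenly once more, and list all these trades.
\end{proof}

We come to the contraction argument.

\begin{lemma}\label{machine}
Let $X$ and $\cE$ be sparse families of blocks and let $L_0\subseteq X$. There are a sparse family $K$ of blocks outside $X\cup\cE$, and a sparse list of nonempty short sets $T_u$, with the following property. For every $L\subseteq X$ with $\partial L=\partial L_0$, the family $K\cup L$ can be partitioned into tilings of the sets $T_u$, one for each $u$.
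\end{lemma}

\begin{proof}
Create a \emph{unit} for each $B\in X$, with support $B$. Create also a unit for each nonempty trade given by Lemma~\ref{trades}, with the support of that trade.

Given $L$, choose a sublist of trades with sum $L-L_0$, and let the units make \emph{requests} as follows. The unit of $B\in X$ requests $B$ if $B\notin L$, and nothing otherwise. The unit of $(F^+,F^-)$ requests the blocks of $F^+$ if this trade is in the sublist, and those of $F^-$ otherwise. The sum of all requests is
\[
X-L+\sum F^-+(L-L_0)=X-L_0+\sum F^-,
\]
where the sums run over all the trades. So the number $d_B$ of requests for a block $B$ does not depend on $L$.

We now treat the point set of $B$ as a single vertex, to be supplied to $d_B$ units that are not known in advance. Suppose that $B$ occurs in the definitions of $p\ge1$ units. Name them $(i,0)$ for $0\le i<p$, and choose $1\le h=O(n)$ with $2^h\ge p$. Add further units $(i,\ell)$ for $0\le i<p$ and $1\le\ell<h$. These have support $B$ and always request $B$. Add also \emph{hubs} $(i,\ell)^*$ for the same pairs, and hubs $(i,h)^*$ for $0\le i<d_B$. Join the hub $(i,\ell)^*$ to those of the units
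\[
(i,\ell),\qquad(i,\ell-1),\qquad(i+2^{\ell-1},\ell-1)
\]
that exist. This is a version of the standard packing network of parallel computing.

We claim that the hubs can be matched perfectly to the units requesting $B$. Let these units on level $0$ be $(i_j,0)$, where $i_0<\dots<i_{d_B-1}$, and put
\[
p_j(\ell)=j+2^\ell\lfloor(i_j-j)/2^\ell\rfloor .
\]
As $i_j-j$ is nondecreasing in $j$, the numbers $p_j(\ell)$ are distinct for each $\ell$. Moreover $p_j(0)=i_j$, $p_j(h)=j$ and $p_j(\ell-1)-p_j(\ell)\in\{0,2^{\ell-1}\}$. Match $(p_j(\ell),\ell)^*$ to $(p_j(\ell-1),\ell-1)$, and match every other hub $(i,\ell)^*$ to $(i,\ell)$. This proves the claim.

Build such a graph for every $B$ that occurs. Each unit is adjacent to $n^{O(1)}$ hubs. Since a trade has at most two blocks through any point, the list containing each $B$ once for each of its hubs and added units is sparse.

To undo the contraction, give each hub belonging to $B$ a $2k$-dimensional subspace $W\supset B$. If the hub has $r\le3$ neighbours, give it the tiling of $W$ and $r-1$ of the tilings of $W\setminus B$ from Lemma~\ref{three}. We place these configurations one at a time by Lemma~\ref{embed}. The points of $W\setminus B$ are chosen evenly. They avoid the supports of the neighbouring units, and the spaces already given to other hubs adjacent to those units. The blocks avoid $X$, $\cE$ and the blocks of earlier hubs, which form a sparse family throughout.

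Let $K$ consist of the blocks of all hubs. Let $T_u$ be the union of the support of $u$ and the sets $W\setminus B$ of its adjacent hubs. This union is disjoint, and the sets $T_u$ are short and form a sparse list.

Given $L$, take the matchings provided by the claim. Each hub hands its tiling of $W$ to the unit matched to it, and one tiling of $W\setminus B$ to each other neighbour. Each $B\in L$ is handed to its own unit. Then every block of $K\cup L$ is used once, and every unit $u$ receives a tiling of $T_u$.
\end{proof}

The last lemma colours almost all the blocks outside the absorbers. It is important that its exponent does not depend on how sparse the absorbers are.

\begin{lemma}\label{approx}
There is an $\varepsilon\in(0,1)$, depending only on $q$ and $k$, such that the following holds with $\eta=N^{-\varepsilon}$. Let $(U_c)_{c\in C}$ be a sparse list of small sets, and let $G$ be a family of blocks such that
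\begin{equation}\label{degrees}
d_G(x)=|\{c:x\notin U_c\}|\quad\text{for all }x\in P.
\end{equation}
Then $G$ has pairwise disjoint subfamilies $G_c$, each consisting of disjoint blocks that miss $U_c$, with two properties. First, each point lies in at most $\eta D$ blocks of $G\setminus\bigcup_cG_c$. Second, if we call $(c,x)$ a gap when $x\notin U_c$ and $G_c$ does not cover $x$, then there are at most $\eta N$ gaps for each $c$ and at most $\eta D$ for each $x$.
\end{lemma}

\begin{proof}
Call $(c,x)$ a \emph{slot} if $x\notin U_c$, and call $(c,B)$ \emph{admissible} if $B\in G$ and $B\cap U_c=\emptyset$. Form a $(t+1)$-uniform hypergraph whose vertices are the blocks of $G$ and the slots. Each admissible pair $(c,B)$ gives the edge $\{B\}\cup\{(c,x):x\in B\}$. By \eqref{degrees} the complement of $G$ is sparse, so all degrees in this hypergraph are $(1+o(1))D$.

We first find a perfect fractional matching with all weights $(1+o(1))/D$. For a real weighting of the edges, let the error $e(v)$ be $1$ minus the total weight at the vertex $v$. Start with the constant weight $1/D$, whose errors are $o(1)$, and alternate the following two corrections.

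The first removes the errors at the slots. Suppose that they are at most $\theta$ in absolute value. For a slot $(c,x)$, consider the $(k+1)$-dimensional subspaces through $x$ all of whose blocks are admissible with $c$. Only a proportion $o(1)$ of all blocks, and of the blocks through $x$, are inadmissible with $c$. Hence there are $\Theta(ND)$ such subspaces. Average the combinations of Lemma~\ref{lattice}(a) over them, multiply by $e(c,x)/M$, and add the result to the weights in colour $c$. This corrects $(c,x)$ and affects no other slot. Do this for every slot. A block lies in $O(N)$ subspaces of dimension $k+1$, each with $O(1)$ points. So each weight changes by $O(\theta/D)$, and each error at a block by $O(\theta)$.

The second removes the errors at the blocks. Suppose that these are at most $\theta$ in absolute value, and that the slots have no error. By \eqref{degrees} we then have $\sum_{x\in B\in G}e(B)=0$ for every $x$. Add $e(B)/n_B$ to each of the $n_B=(1+o(1))D$ edges at $B$. Each weight changes by $O(\theta/D)$, and the new error at the slot $(c,x)$ is
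\[
-\sum_{x\in B\in G}e(B)\left(\frac{\mathbf 1[(c,B)\text{ is admissible}]}{n_B}-\frac1D\right)=o(1)\cdot\theta .
\]

Thus each round of two corrections multiplies the largest error by $o(1)$. The weights converge to a perfect fractional matching $w$, and each changes by $o(1/D)$ in total.

Keep each edge independently with probability $Dw(c,B)/2$. By Chernoff's inequality we may assume that all degrees become $(1\pm N^{-1/3})D/2$. Two vertices lie in $O(D/N)$ edges. Apply Theorem~\ref{egj} with $\Delta=(1+N^{-1/3})D/2$ and $\delta=1/(2k)$, noting that $\Delta^\delta=O(N^{1/2})$. We use one weight function for each of the following vertex sets: the blocks of $G$ through a given point, the slots with a given colour, and the slots with a given point. The weight of an edge is the size of its intersection with the set. Each set has size $\Omega(N)$, so the theorem applies. The matching obtained covers all but a proportion $O(N^{-1/3}+\Delta^{-\zeta})$ of each set, and its edges of colour $c$ give $G_c$.
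\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\eta$ from Lemma~\ref{approx} and put $\rho=\eta^{1/(3t)}$. Choose $X_0\subseteq H$ and $Y_c\subseteq P\setminus Z_c$ at random, including every element independently with probability $\rho$. With high probability $X_0$ is sparse, the $Y_c$ form a sparse list of small sets, and
\begin{enumerate}[(A)]
\item every block is contained in at least $\eta^{1/3}D/2$ of the sets $Y_c$;
\item for all $c$ and $x\notin Z_c$, at least $\eta^{1/3}D/2$ blocks $B\in X_0$ satisfy $x\in B$ and $B\setminus\{x\}\subseteq Y_c$.
\end{enumerate}
Everything except (B) follows from (i) and Chernoff's inequality. For (B), the number of blocks $B\in H$ through $x$ with $B\setminus\{x\}\subseteq Y_c$ has mean $(1-o(1))\rho^{t-1}D$, and each point affects it by $O(D/N)$. By McDiarmid's inequality it is at least $\frac34\rho^{t-1}D$ except with probability $\exp(-\Omega(N^{1/3}))$. Chernoff's inequality for $X_0$ then gives (B). Fix such a choice.

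\medskip\noindent\emph{Setting aside the absorbers.}
Apply Lemma~\ref{points}, avoiding $X_0$ and the blocks outside $H$. Put $X=X_0\cup\bigcup_c\cF_c$. Each $\cF_c$ contains a tiling of $Y_c\cup R_c$. Delete one such tiling from $X$ for each $c$, and call the remainder $L_0$. Apply Lemma~\ref{machine} to $X$ and $L_0$, again avoiding the blocks outside $H$, to obtain $K$ and the sets $T_u$.

We colour the sets $T_u$ greedily, so that those of colour $c$ are disjoint from one another and from $Z_c\cup Y_c\cup R_c$. These requirements exclude $o(D)$ colours at each step, since $T_u$ is short and all the lists are sparse. There are at most $N^{1-\gamma}D$ sets $T_u$ for some constant $\gamma>0$. So we may also exclude the $o(D)$ colours already used at least $N^{1-\gamma/2}$ times. The union $T^c$ of the sets of colour $c$ is then small.

Put $U_c=Z_c\cup Y_c\cup R_c\cup T^c$ and $G=H\setminus(X\cup K)$. The case $L=L_0$ of Lemma~\ref{machine} shows that $[T^c]=0$ and
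\begin{equation}\label{ref}
\partial K+\partial L_0=\sum_cT^c .
\end{equation}
By the definition of $L_0$ it follows that $\partial K+\partial X=\sum_c(U_c\setminus Z_c)$. Together with (iii), this gives \eqref{degrees}. Apply Lemma~\ref{approx}, and give the blocks of $G_c$ colour $c$.

\medskip\noindent\emph{Colouring the rest of $G$.}
At most $\eta ND$ blocks of $G$ are uncoloured. We give each such block $B$ in turn a colour $c$ with $B\subseteq Y_c$. We exclude the colours given at this stage to blocks meeting $B$, and those already used at least $\sqrt\eta N$ times at this stage. At most $(t\eta+\sqrt\eta)D$ colours are excluded, so (A) leaves a choice.

\medskip\noindent\emph{Filling the gaps.}
For each gap $(c,x)$ in turn we choose an uncoloured block $B$ as in (B) and give it colour $c$. Call the points of $B\setminus\{x\}$ its \emph{auxiliary} points. We require that none of them is already covered in colour $c$, and that none has already been auxiliary $\sqrt\eta D$ times or more. This excludes $O(\sqrt\eta N)$ points of $Y_c$, and hence $O(\sqrt\eta D)$ blocks through $x$. At most $(\eta+\sqrt\eta)D+1$ blocks of $X_0$ through $x$ have been coloured before. Since $\sqrt\eta=o(\eta^{1/3})$, (B) leaves a choice.

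\medskip\noindent\emph{Absorbing.}
The blocks of colour $c$ now tile $P\setminus(Z_c\cup Y_c'\cup R_c\cup T^c)$ for some $Y_c'\subseteq Y_c$. By (ii) and $[T^c]=0$ we have $[Y_c'\cup R_c]=0$. So $\cF_c$ contains a tiling of $Y'_c\cup R_c$, and we give its blocks colour $c$.

Let $L$ be the set of blocks of $X$ that are still uncoloured. The family $H\setminus(K\cup L)$ has been partitioned into tilings of the sets $P\setminus(Z_c\cup T^c)$. By (iii), $\partial K+\partial L=\sum_cT^c$, and comparison with \eqref{ref} gives $\partial L=\partial L_0$. Hence Lemma~\ref{machine} partitions $K\cup L$ into tilings of the sets $T_u$. Give each of these tilings the colour of its set. Now every block of $H$ has exactly one colour, and the blocks of colour $c$ tile $P\setminus Z_c$.
\end{proof}

\section{Open problems}\label{problems}

Our $n_0$ depends on both $q$ and $k$, and the proof says nothing about smaller dimensions.

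\begin{problem}
Does a parallelism exist whenever $k\mid n$? Failing that, can $n_0$ in Theorem~\ref{par} be chosen independently of $q$?
\end{problem}

Baranyai's theorem also has a form for $k\nmid n$, in which perfect matchings are replaced by matchings. Let $\nu$ be the largest number of pairwise disjoint blocks in $V$, and recall that there are $ND/t$ blocks in all.

\begin{problem}\label{index}
For fixed $q$ and $k$ and all large $n$, can the blocks be partitioned into $\lceil ND/(t\nu)\rceil$ families of pairwise disjoint blocks?
\end{problem}

For $k=2$ the least possible number of families is the \emph{chromatic index} of the projective space. It was studied by Beutelspacher, Jungnickel and Vanstone \cite{BJV}, and determined for $q=2$ by Meszka \cite{Mes}. Theorem~\ref{main} gives a positive answer to Problem~\ref{index} for lines over every finite field.

\begin{theorem}
Let $k=2$, so that $D=(q^{n-1}-1)/(q-1)$, and let $n$ be sufficiently large in terms of $q$. The chromatic index is $D$ if $n$ is even, and $D+q+1$ if $n$ is odd.
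\end{theorem}

\begin{proof}
By Theorem~\ref{par} we may assume that $n$ is odd. Beutelspacher \cite{Beu75} proved that every family of disjoint lines then misses at least $q^2$ points. Since $N=qD+1$, the number of families needed is at least $ND/(N-q^2)>D+q$.

For the upper bound we use a standard construction. In a space of dimension $m\ge2d$, the complement of a subspace $U$ of codimension $d$ can be partitioned into $d$-dimensional subspaces. Indeed, identify $U$ with $\F_{q^{m-d}}$ and a direct complement of $U$ with a subspace of this field, and take the graphs of the maps $x\mapsto ax$. Apply this repeatedly with $d=4$ until the dimension is $5$ or $7$, and then with $d=2$. We obtain a partition of $P$ into one $3$-dimensional subspace, $O(1)$ lines, and $(N-O(1))/((q+1)(q^2+1))$ subspaces of dimension $4$.

An \emph{affine plane} is a $3$-dimensional subspace with a line removed. A $4$-dimensional subspace can be partitioned into lines, and also into one line and $q+1$ affine planes. The first option shows that the complement in $P$ of some affine plane has a tiling. By symmetry this holds for every affine plane.

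Take $q+1$ copies of our partition. Break each $3$-dimensional part into a line and an affine plane. Break exactly $D/(q+1)$ of the $4$-dimensional parts in the second way, and all others into lines. The number $D/(q+1)$ is an integer because $n-1$ is even, and there are enough parts because $1/(q+1)<q/(q^2+1)$. We now have $D+q+1$ affine planes and at most $N$ lines, which together cover each point exactly $q+1$ times.

Start a set $Z_c$ from each affine plane. Add the lines one at a time, each to a set that is disjoint from it and has received fewer than $2q$ lines. At most $(q+1)^2+N/(2q)<D$ sets are unavailable at any step. The resulting sets have bounded size, their complements lie in $\Lambda$, and each point lies outside exactly $D$ of them. Theorem~\ref{main}, with $\beta=1/2$ and $H$ the set of all lines, gives the required partition.
\end{proof}

\end{document}
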